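\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[colorlinks=false]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\hd}{\mathcal{H}^{d-1}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\be}{\mathbf{e}}
\newcommand{\bh}{\mathbf{h}}
\newcommand{\bm}{\mathbf{m}}
\newcommand{\bb}{\boldsymbol{\beta}}
\newcommand{\dx}{\,\mathrm{d}x}
\newcommand{\dy}{\,\mathrm{d}y}
\newcommand{\dH}{\,\mathrm{d}\mathcal{H}^{d-1}}
\DeclareMathOperator{\Dev}{Dev}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title[Partial regularity of the jump set with $p(\cdot)$-growth]{Partial regularity of the jump set for free-discontinuity problems with $p(\cdot)$-growth}
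\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the jump set of a minimizer of a free-discontinuity energy with $p(\cdot)$-growth coincides, up to a null set, with a closed set which is a $C^{1,\gamma}$ hypersurface outside a singular set of dimension less than $d-1$. The exponent is strongly log-H\"older continuous. The bulk density may be vectorial and nonconvex, provided its behavior at infinity is convex and satisfies a decay condition, which holds for all uniformly convex systems in dimensions two and three. The surface density may be anisotropic and may depend on the jump opening. The proof uses no first variation, no monotonicity formula and no density lower bound: the bulk energy is shown to decay together with the deviation of the jump set from a perimeter minimizer.
\end{abstract}

\maketitle

\section{Introduction}

The Mumford--Shah model of image segmentation \cite{MS} and the variational theory of brittle fracture \cite{FM} lead to the minimization of energies of the form
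\begin{equation}\label{eq:intro}
\int_\Omega f(x,\nabla u)\dx+\int_{J_u}\tilde g(x,[u],\nu_u)\dH ,
\end{equation}
where $u\colon\Omega\subset\R^d\to\R^m$, and $J_u$ is the jump set of $u$, with normal $\nu_u$ and opening $[u]=u^+-u^-$. For superlinear $f$ and for $\tilde g$ bounded away from zero, {\sc Ambrosio}'s theory \cite{Amb} provides minimizers in the space $GSBV$ under natural convexity conditions. Their jump set, however, is only known to be rectifiable. Before $J_u$ can be regarded as an edge or a crack, one has to answer two questions: is it essentially closed, and is it a smooth surface away from a small set?

For the Mumford--Shah functional, that is, for $f=|\xi|^2$ and $\tilde g=1$, both answers are classical. Closedness is due to {\sc De Giorgi, Carriero and Leaci} \cite{DCL}. Partial $C^{1,\gamma}$ regularity was proved by {\sc Ambrosio, Fusco and Pallara} \cite{AP,AFP97} in every dimension, and by {\sc David} \cite{Dav96} in the plane (see also \cite{Bon}). The singular set has dimension less than $d-1$ by \cite{Dav96,Rig,MaSo}. We refer to \cite{AFP,Dav,DF,DPF,Lem} for this theory and its refinements.

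Beyond the model case, the two questions have had different histories. Closedness has been extended to several classes of nonlinear and anisotropic energies \cite{CL,FF,FMT}. The smoothness results we are aware of all concern a quadratic bulk energy and an isotropic surface energy. This includes the work on thermal insulation \cite{Kri} and on the Griffith energy \cite{BIL,LL,FLS}; for recent progress on the latter see \cite{Lab}. These proofs rest on the linear equation solved by $u$ and on tools adapted to the area functional, such as its first variation or the regularity theory of minimal sets.

The same gap is present for variable exponents, where $f(x,\xi)$ grows like $|\xi|^{p(x)}$. Lower semicontinuity was established in \cite{DCLV}. {\sc Scilla, Solombrino and Stroffolini} \cite{SSS} proved that, for log-H\"older exponents, the class of energies \eqref{eq:intro} is compact under $\Gamma$-convergence and that bulk and surface terms do not interact in the limit. {\sc Leone, Scilla, Solombrino and Verde} \cite{LSSV} obtained closedness of the jump set under the strong log-H\"older condition. Its smoothness has remained open.

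\medskip
\noindent\emph{Description of our results.} We answer the second question, under the condition on the exponent used in \cite{LSSV}, for the functionals
\begin{equation}\label{eq:F}
\F(u,U)=\int_U f(x,\nabla u)\dx+\int_{J_u\cap U}\big(1+\psi([u])\big)\,g(x,\nu_u)\dH .
\end{equation}
Here $g$ is an elliptic anisotropy and $\psi\ge0$ is a subadditive cohesive law, possibly zero. The density $f$ behaves like $N(x,\xi)^{p(x)}$ for large $\xi$, with $N(x,\cdot)$ convex. The frozen integrands $N(x_0,\cdot)^{p(x_0)}$ have to satisfy a decay estimate on half-balls. This holds for $N=a(x)|\xi|$ in all dimensions, and for every uniformly convex $N$ if $m=1$ or $d\le3$ (Proposition~\ref{prop:cases}). No structure is required of $f$ at bounded gradients. Thus the density $\dist^{p(x)}(\xi,SO(d))$ of nonlinear elasticity and its quasiconvex envelope are admissible.

Our main result, Theorem~\ref{thm:main}, states that the jump set of an almost minimizer of \eqref{eq:F} is essentially closed, and is a $C^{1,\gamma}$ hypersurface outside a closed set whose Minkowski dimension is locally less than $d-1$. To our knowledge this is new already for $\int|\nabla u|^p\dx+\hd(J_u)$ with a constant $p\ne2$, and, when $d\geq3$, for the Dirichlet integral coupled with an anisotropic perimeter. It follows from an $\eps$-regularity statement, Theorem~\ref{thm:eps}, whose only hypothesis is that $u$ be close \emph{in measure} to a function with two values. The case of a single value contains the closedness theorem.

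The proof is organized differently from the classical ones. Near a jump point, a level set $E$ of $u$ separates the two phases. We consider the sum of three quantities: the bulk energy, the area of $J_u\setminus\partial^*E$, and the amount by which $E$ fails to minimize the anisotropic perimeter. A single blow-up argument (Proposition~\ref{prop:blowup}) shows that this sum decays. The key observation is that the third quantity controls the failure of the Sobolev inequality on $E$. The resulting error is of higher order, so one can build competitors on the two sides of $\partial^*E$ without knowing anything about the shape of this set. Once the decay is established, $E$ is an almost minimizer of the perimeter and $J_u=\partial^*E$.

Several ingredients come from earlier work. Discarding a set whose volume is superlinear in the energy is the device of \cite{DCL}. The use of level sets to close the holes of $J_u$, and the comparison with minimal sets, appear in \cite{Dav,Rig,Lem,LL}. Isoperimetric inequalities derived from minimality go back to \cite{BG,DS}. The penalization in Lemma~\ref{lem:flat} is in the spirit of \cite{CiL}, and the passage from porosity to dimension is as in \cite{Dav96,Rig,MaSo}.

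We do not obtain the bound $d-2$ for the dimension of the singular set, which is the expected one for the Mumford--Shah functional. We also leave open the case of exponents that are merely log-H\"older continuous. Some restriction on the bulk term is to be expected, since Sobolev minimizers can be singular for convex systems in high dimension \cite{SY} and for polyconvex ones in the plane \cite{GT}.

\medskip
\noindent\emph{Outline of the paper.} Section~\ref{sec:prel} contains the notation, some compactness results, and two lemmas on sets of nearly minimal perimeter. In Section~\ref{sec:main} we state the main results and prove the $\eps$-regularity theorem. The blow-up result on which it relies is stated in Section~\ref{sec:blowup} and proved in Section~\ref{sec:proofblowup}. In Section~\ref{sec:size} we estimate the singular set. In Appendix~\ref{sec:app} we verify the decay condition in the cases listed above.

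\section{Basic notation and preliminaries}\label{sec:prel}

Let $d\ge2$, $m\ge1$, and let $\Omega\subset\R^d$ be open. We fix an open set $\Omega'\Subset\Omega$. Constants may depend on $\Omega'$ and on the data of the problem. We write $B_r(x)$ for open balls, $B_r=B_r(0)$, and $|A|$ for the Lebesgue measure of $A$. Given a set $E$, we put $E^+:=E$ and $E^-:=\R^d\setminus E$. Its essential boundary is $\partial^*E$, and $E^{(0)}$, $E^{(1)}$ are its points of density $0$ and $1$. Inclusions between $(d-1)$-dimensional sets are understood up to $\hd$-null sets. Half-spaces are open, and their boundary need not contain the origin. We refer to \cite{AFP,Mag} for $BV$ functions and sets of finite perimeter.

\subsection{The space $GSBV^{p(\cdot)}$}
The exponent $p\colon\Omega\to\R$ satisfies
\begin{enumerate}[label=(P\arabic*)]
\item\label{P1} $1<p^-\le p(x)\le p^+<+\infty$;
\item\label{P2} $|p(x)-p(y)|\le\omega(|x-y|)$, where $\omega$ is nondecreasing and $\omega(r)\log(1/r)\to0$ as $r\to0$.
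\end{enumerate}
We denote by $GSBV^{p(\cdot)}(U;\R^m)$ the space of all $u\in GSBV(U;\R^m)$ such that $\int_U|\nabla u|^{p(x)}\dx+\hd(J_u)<+\infty$. For bounded $U$ it is a vector space contained in $GSBV^{p^-}(U;\R^m)$, see \cite[Section~2]{DFT}. If $\Phi$ is bounded and Lipschitz, then $\Phi\circ u\in SBV$, $J_{\Phi\circ u}\subset J_u$, and $|\nabla(\Phi\circ u)|\le\mathrm{Lip}(\Phi)|\nabla u|$.

We use Ambrosio's theorem \cite{Amb} in the following form. Let $q>1$, and let $\|\nabla v_k\|_{L^q}+\hd(J_{v_k})$ be bounded. If $v_k\to v$ in measure, then $v\in GSBV^q$ and $\nabla v_k\rightharpoonup\nabla v$ in $L^q$. If $(v_k)$ is bounded in $L^\infty$, then a subsequence converges in measure.

\begin{lemma}\label{lem:sobolev}
Let $U$ be bounded, open and convex, and let $q>1$. Let $v_k\in GSBV^q(U;\R^m)$, with $\|\nabla v_k\|_{L^q}+\hd(J_{v_k})$ bounded and $\hd(J_{v_k}\cap U')\to0$ for every $U'\Subset U$. Then, up to a subsequence, there are $c_k\in\R^m$ and $v\in W^{1,q}(U;\R^m)$ such that $v_k-c_k\to v$ in measure.
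\end{lemma}

\begin{proof}
On every ball compactly contained in $U$ this is \cite[Theorem~3.5]{DCL}, with medians as constants (see also \cite[Theorem~2.8]{SSS}). The difference of the constants of two overlapping balls converges. Since $U$ is connected, one sequence of constants works for all balls. Finally, $\nabla v\in L^q(U)$ and $U$ is a Lipschitz domain.
\end{proof}

We also recall the piecewise Poincar\'e inequality \cite[Theorem~2.3]{Fr}, see also \cite[Theorem~2.9]{SSS}.

\begin{theorem}\label{thm:pp}
Let $u\in GSBV^q(B_1;\R^m)$, $q>1$. There are a Caccioppoli partition $(P^l)_l$ of $B_1$ and $b^l\in\R^m$ such that $v:=u-\sum_lb^l\chi_{P^l}\in SBV(B_1;\R^m)$ and
\[
\sum_l\hd(\partial^*P^l\cap B_1\setminus J_u)\le C,\qquad\|v\|_{L^\infty}\le C\|\nabla u\|_{L^1}.
\]
\end{theorem}

\subsection{Sets with small deviation from minimality}
Let $L\ge1$. The anisotropy $g\colon\Omega\times\R^d\to[0,+\infty)$ satisfies
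\begin{enumerate}[label=($g$\arabic*)]
\item\label{g1} $g(x,\cdot)$ is a norm with $L^{-1}|\nu|\le g(x,\nu)\le L|\nu|$; moreover $g$ is of class $C^3$ on $\{\nu\ne0\}$, and $D^2_\nu g(x,\nu)$ is positive definite on $\nu^\perp$.
\end{enumerate}
For a rectifiable set $\Gamma$ let $G(\Gamma):=\int_\Gamma g(x,\nu_\Gamma)\dH$. For a set $E$ of finite perimeter in a ball $B=B_r(x)$ we define $P(E,B):=G(\partial^*E\cap B)$ and
\begin{gather*}
\bm(E,B):=\inf\{P(F,B):F\triangle E\Subset B\},\qquad\Dev(E,B):=P(E,B)-\bm(E,B),\\
\bb(E,B):=\inf\{r^{-d}|(E\triangle H)\cap B|:H\text{ a half-space}\}.
\end{gather*}
The deviation $\Dev(E,B)$ is nondecreasing in $B$, and it does not change if $E$ is replaced by its complement. Using $F$ in a slightly smaller ball and $E$ outside it, one finds that
\begin{equation}\label{eq:trace}
\bm(E,B)\le P(F,B)+L\int_{\partial B}|\chi_E-\chi_F|\dH
\end{equation}
for every set $F$ of finite perimeter, where inner traces are used on $\partial B$.

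\begin{lemma}\label{lem:iso}
There are $C,c_0>0$, depending only on $d$ and $L$, with the following property. Let $E$ have finite perimeter in $B_r(x)$, let $D\in\{E^+,E^-\}$, and let $A\subset D$ have finite perimeter in $B_r(x)$. Set
\[
Q(\rho):=\hd\big(\partial^*A\cap D^{(1)}\cap B_\rho(x)\big)+\Dev(E,B_\rho(x)).
\]
\begin{enumerate}[label=\textup{(\roman*)}]
\item If $A\Subset B_r(x)$, then $\hd(\partial^*A)\le CQ(r)$.
\item If $|A\cap B_r(x)|\le c_0r^d$, then $|A\cap B_{3r/4}(x)|^{\frac{d-1}d}\le CQ(r)$.
\item If $|A\cap B_r(x)|\le c_0r^d$ and $Q(\rho)\le c_0\rho^{d-1}$ for all $\rho\le r$, then $x\notin A^{(1)}$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) We have $\partial^*A\subset D^{(1)}\cup\partial^*D$. Comparing $D$ with $D\setminus A$ gives
\[
G(\partial^*A\cap\partial^*D)\le G(\partial^*A\cap D^{(1)})+\Dev(E,B_r(x)).
\]

(ii) Let $V(s):=|A\cap B_s(x)|$. By (i) applied to $A\cap B_s(x)$ and by the isoperimetric inequality, $V(s)^{(d-1)/d}\le C'(Q(r)+V'(s))$ for a.e.\ $s<r$. Suppose that $V(3r/4)^{(d-1)/d}>2C'Q(r)$. Then $(V^{1/d})'\ge1/(2dC')$ on $(3r/4,r)$, so that $V(r)\ge(8dC')^{-d}r^d$. This is impossible for small $c_0$.

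(iii) If $V(\rho)\le c_0\rho^d$, then (ii) gives $V(3\rho/4)\le(Cc_0)^{d/(d-1)}\rho^d\le c_0(3\rho/4)^d$, provided $c_0$ is small. We iterate this, and we take $c_0<|B_1|$.
\end{proof}

The regularity theory for elliptic integrands \cite{Bom,SS} enters through the following known estimate.

\begin{theorem}\label{thm:lambda}
There are $C,\delta_0>0$ such that the following holds. Let $B=B_r(x)\subset\Omega'$, and suppose that $P(F,B)\le P(F',B)+\Lambda|F\triangle F'|$ whenever $F\triangle F'\Subset B$. If $\bb(F,B)+\Lambda r+r\le\delta_0$, then
\[
\bb(F,B_{\theta r}(x))\le C\theta^{1/2}\big(\bb(F,B)+\Lambda r+r\big)\qquad\text{for }0<\theta\le1/16 .
\]
\end{theorem}

This is a standard consequence of the density estimates and the $\eps$-regularity theorem for $(\Lambda,r_0)$-minimizers, see \cite[Sections~2--3]{DPM}. Indeed, rescale $B$ to $B_1$, and let $H$ be an optimal half-space. Either $\partial F$ misses $B_{1/16}$, or $\partial F\cap B_{1/4}$ is the graph over $\partial H$ of a function $\phi$ bounded in $C^{1,1/2}$. In the second case the Euler--Lagrange equation is a uniformly elliptic equation $\mathrm{div}(a\nabla\phi)=\mathrm{div}\,b+h$, with $a\in C^{0,1/2}$ and $\|b\|_{C^{0,1/2}}+\|h\|_{L^\infty}\le C(\Lambda r+r)$. The interior Schauder estimate bounds $[\nabla\phi]_{1/2}$ by $C(\|\phi\|_{L^1}+\Lambda r+r)$.

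\begin{lemma}\label{lem:flat}
There are $C_1\ge1$ and $\delta_1>0$ such that the following holds. Let $B=B_r(x)\subset\Omega'$, let $E$ have finite perimeter in $B$, and set $\varrho:=(r^{1-d}\Dev(E,B))^{1/2}$. If $\bb(E,B)+\varrho+r\le\delta_1$, then
\[
\bb(E,B_{\theta r}(x))\le C_1\theta^{1/2}\bb(E,B)+C_1\theta^{-d}(\varrho+r)\qquad\text{for }0<\theta\le1/32 .
\]
\end{lemma}

\begin{proof}
Let $F$ minimize $P(F,B)+\frac\varrho r|F\triangle E|$ under the constraint $F\triangle E\subset\overline{B_{r/2}(x)}$. If $\varrho=0$, take $F=E$. Comparison with $E$ gives $|F\triangle E|\le\varrho r^d$. Now apply Theorem~\ref{thm:lambda} to $F$ in $B_{r/2}(x)$, with $\Lambda=\varrho/r$.
\end{proof}

\section{The regularity result}\label{sec:main}

We consider the functional \eqref{eq:F} under \ref{P1}, \ref{P2}, \ref{g1}, and
\begin{enumerate}[label=($g$\arabic*),start=2]
\item\label{g2} $\psi\colon\R^m\to[0,+\infty)$ is bounded, Lipschitz, even and subadditive.
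\end{enumerate}
The Borel function $f\colon\Omega\times\R^{m\times d}\to[0,+\infty)$ satisfies
\begin{enumerate}[label=($f$\arabic*)]
\item\label{f1} there is a continuous function $N(x,\xi)$, convex and positively $1$-homogeneous in $\xi$, with $L^{-1}|\xi|\le N(x,\xi)\le L|\xi|$, such that for every $\eta>0$ and a suitable $C_\eta$
\[
|f(x,\xi)-N(x,\xi)^{p(x)}|\le\eta|\xi|^{p(x)}+C_\eta\qquad\text{for all }x,\xi .
\]
\end{enumerate}
Given $x_0\in\Omega$, let $q:=p(x_0)$ and $f_0:=N(x_0,\cdot)^q$. If $H$ is a half-space, we call $v\in W^{1,q}(H\cap B_R;\R^m)$ a \emph{free minimizer} in $H\cap B_R$ if it minimizes $\int_{H\cap B_R}f_0(\nabla v)\dy$ among the functions of this space which agree with $v$ near $\partial B_R$. No condition is imposed on $\partial H$, and the case $B_R\subset H$ is included. We require that
\begin{enumerate}[label=($f$\arabic*),start=2]
\item\label{f2} there are $C_*,\alpha_*>0$ such that, for every $x_0$ and $H$, every free minimizer in $H\cap B_1$ satisfies
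\[
\int_{H\cap B_\rho}|\nabla v|^q\dy\le C_*\rho^{d-1+\alpha_*}\int_{H\cap B_1}|\nabla v|^q\dy\qquad\text{for }0<\rho<1 .
\]
\end{enumerate}
We say that $N$ is \emph{uniformly convex} if $N(x,\cdot)^2$ is $C^2$ away from the origin, and the eigenvalues of its Hessian lie between two positive constants independent of $x$ and $\xi$. The next result is proved in Appendix~\ref{sec:app}.

\begin{proposition}\label{prop:cases}
Condition \ref{f2} holds in each of the following cases:
\textup{(i)} $N(x,\xi)=a(x)|\xi|$;
\textup{(ii)} $m=1$ and $N$ is uniformly convex;
\textup{(iii)} $d\le3$ and $N$ is uniformly convex.
\end{proposition}

Fix $\kappa\ge0$ and $\sigma>0$. A function $u\in GSBV^{p(\cdot)}(\Omega;\R^m)$ is an \emph{almost minimizer} if
\begin{equation}\label{eq:almost}
\F(u,B_r(x))\le\F(v,B_r(x))+\kappa r^{d-1+\sigma}
\end{equation}
whenever $v\in GSBV^{p(\cdot)}(\Omega;\R^m)$, $\{u\ne v\}\Subset B_r(x)\Subset\Omega$, and $r\le1$. We denote by $K_u$ the support in $\Omega$ of the restriction of $\hd$ to $J_u$. Thus $K_u$ is relatively closed and $u\in W^{1,p(\cdot)}_{\rm loc}(\Omega\setminus K_u;\R^m)$.

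\begin{theorem}[Partial regularity]\label{thm:main}
Assume \ref{P1}--\ref{P2}, \ref{f1}--\ref{f2} and \ref{g1}--\ref{g2}. There is $\gamma>0$ such that, for every almost minimizer $u$, there is a relatively closed set $\Sigma\subset K_u$ with the following properties:
\begin{enumerate}[label=\textup{(\roman*)}]
\item $\hd(K_u\triangle J_u)=0$;
\item $K_u\setminus\Sigma$ is a hypersurface of class $C^{1,\gamma}$;
\item every compact subset of $\Sigma\cap\Omega'$ has upper Minkowski dimension at most $d-1-\delta'$, where $\delta'>0$ depends on $\Omega'$ and on the data, but not on $u$.
\end{enumerate}
\end{theorem}

\begin{remark}
Minimizers of $\F$ under boundary conditions satisfy \eqref{eq:almost} with $\kappa=0$. If $f=a(x)|\xi|^{p(x)}$ and $\psi$ is a nondecreasing function of the modulus of the jump, then minimizers of $\F(u,\Omega)+\int_\Omega|u-h|^s\dx$, with $h\in L^\infty$ and $s\ge1$, satisfy \eqref{eq:almost} with $\sigma=1$. To see this, project $u$ and its competitors onto the ball of radius $\|h\|_{L^\infty}$.
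\end{remark}

\begin{definition}\label{def:elem}
Let $\ell:=r^{1-1/p(x_0)}$. The ball $B_r(x_0)$ is \emph{$\eps$-elementary} for $u$ if there are a half-space $H$ and $c^+,c^-\in\R^m$ such that
\[
|c^+-c^-|\ge\ell,\qquad\big|\{x\in B_r(x_0)\cap H^\pm:|u(x)-c^\pm|>\eps\ell\}\big|\le\eps r^d ,
\]
and either $B_r(x_0)\subset H$ (\emph{one phase}) or $x_0\in\partial H$ (\emph{two phases}).
\end{definition}

\begin{theorem}[$\eps$-regularity]\label{thm:eps}
Under the assumptions of Theorem~\ref{thm:main} there are $\eps,c>0$ with the following property. Let $u$ be an almost minimizer, and let $B_r(x_0)\subset\Omega'$ be $\eps$-elementary, with $r\le\eps$. If there is one phase, then $K_u\cap B_{r/16}(x_0)=\emptyset$. If there are two phases, then $K_u\cap B_{r/16}(x_0)$ is a $C^{1,\gamma}$ hypersurface which agrees with $J_u\cap B_{r/16}(x_0)$ up to a null set, and $\hd(J_u\cap B_{r/32}(x_0))\ge cr^{d-1}$.
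\end{theorem}

Decreasing $\sigma$, we assume from now on that
\begin{equation}\label{eq:sigma}
2\sigma\le1-1/p^- .
\end{equation}
Comparing $u$ with $u\chi_{\Omega\setminus B_s(x)}$ and letting $s\uparrow r$, we obtain
\begin{equation}\label{eq:upper}
\int_{B_r(x)}|\nabla u|^{p(y)}\dy+\hd(J_u\cap B_r(x))\le Cr^{d-1}\qquad\text{if }B_r(x)\subset\Omega',\ r\le1 .
\end{equation}
For a set $E$ of finite perimeter in a ball $B$ we define the \emph{excess energy} and the \emph{area of the holes} by
\begin{align*}
\be(E,B)&:=\int_B|\nabla u|^{p(x)}\dx+\hd(B\cap J_u\setminus\partial^*E)+\Dev(E,B),\\
\bh(E,B)&:=\hd(B\cap\partial^*E\setminus J_u).
\end{align*}
Both are nondecreasing in $B$.

\subsection{Blow-up sequences}\label{sec:blowup}
A \emph{blow-up sequence} consists of almost minimizers $u^{(k)}$, balls $B_{r_k}(x_k)\subset\Omega'$, and numbers $\eps_k\in(0,1]$, such that
\[
x_k\to x_0,\qquad r_k\to0,\qquad r_k^\sigma=o(\eps_k).
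\]
Let $q$ and $f_0$ be associated with $x_0$ as above. We set $\lambda_k:=(\eps_k/r_k)^{1/p(x_k)}$ and $\ell_k:=\lambda_kr_k$. For $y\in B_1$ and $x=x_k+r_ky$ we put
\begin{gather*}
u_k(y):=\ell_k^{-1}u^{(k)}(x),\qquad p_k(y):=p(x),\\
f_k(y,\xi):=\lambda_k^{-p(x_k)}f(x,\lambda_k\xi),\qquad g_k(y,\nu):=g(x,\nu).
\end{gather*}
We write $J_k:=J_{u_k}$, and $G_k,P_k,\bm_k,\Dev_k$ for the quantities defined by $g_k$. Dividing the energy by $\eps_kr_k^{d-1}$ leads to
\[
\F_k(v):=\int_{B_1}f_k(y,\nabla v)\dy+\frac{S_k(v,B_1)}{\eps_k},
\]
where
\[
S_k(v,U):=\int_{J_v\cap U}\big(1+\psi(\ell_k[v])\big)g_k(y,\nu_v)\dH .
\]
By \eqref{eq:almost} and \eqref{eq:upper}, $\hd(J_k)\le C$ and
\begin{equation}\label{eq:mink}
\F_k(u_k)\le\F_k(v)+o(1)\qquad\text{whenever }\{v\ne u_k\}\Subset B_1 ,
\end{equation}
uniformly in $v$. By \eqref{eq:sigma} we have $\ell_k\le r_k^{2\sigma}$, hence
\begin{equation}\label{eq:ell}
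\ell_k\,r_k^{-\sigma}=o(\eps_k).
\end{equation}

Since $\lambda_k\to+\infty$ and $\lambda_k\le1/r_k$, condition \ref{P2} gives $\lambda_k^{p_k(y)-p(x_k)}\to1$ uniformly. Hence, by \ref{f1}, $f_k\to f_0$ uniformly for $y\in B_1$ and bounded $\xi$, and
\[
C^{-1}|\xi|^{p_k(y)}-o(1)\le f_k(y,\xi)\le C|\xi|^{p_k(y)}+o(1).
\]
Moreover, if $\nabla u_k\rightharpoonup\xi$ in $L^{p^-}(B_1)$, then for every open $U\subset B_1$
\begin{equation}\label{eq:lsc}
\int_Uf_0(\xi)\dy\le\liminf_k\int_Uf_k(y,\nabla u_k)\dy .
\end{equation}
Indeed, replacing $\nabla u_k$ by $\nabla u_k\chi_{\{|\nabla u_k|\le T\}}$ changes it by at most $CT^{1-p^-}$ in $L^1$. One then uses the uniform convergence of $f_k$ and the convexity of $f_0$, and lets $T\to+\infty$.

Given sets $E_k$ of finite perimeter in $B_1$, let
\[
\be_k(s):=\int_{B_s}|\nabla u_k|^{p_k}\dy+\frac1{\eps_k}\Big(\hd(B_s\cap J_k\setminus\partial^*E_k)+\Dev_k(E_k,B_s)\Big).
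\]
Up to a factor $1+o(1)$, this is the excess energy of $x_k+r_kE_k$ in $B_{sr_k}(x_k)$, divided by $\eps_kr_k^{d-1}$.

\begin{proposition}\label{prop:blowup}
Consider a blow-up sequence with either $\eps_k\to0$ or $\eps_k\equiv1$. Let $E_k$ be sets of finite perimeter in $B_1$, let $H$ be a half-space, and let $c_k^\pm\in\R^m$. Define $z_k:=u_k-c_k^\pm$ on $E_k^\pm$. Assume that
\begin{enumerate}[label=\textup{(\alph*)}]
\item $\sup_k\be_k(1)<+\infty$ and $\hd(B_1\cap\partial^*E_k\setminus J_k)=o(\eps_k)$;
\item $\chi_{E_k}\to\chi_H$ and $z_k\to v$ in measure in $B_1$, where $v$ is of class $W^{1,p^-}$ on each of the two sets $H^\pm\cap B_1$.
\end{enumerate}
Then $\int_{B_1}|\nabla v|^q\dy\le C\liminf_k\be_k(1)$, the function $v$ is a free minimizer on each side of $\partial H$ in $B_{1/2}$, and
\begin{equation}\label{eq:nodefect}
\limsup_k\be_k(s)\le C\int_{B_s}|\nabla v|^q\dy\qquad\text{for }0<s<1/2 .
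\end{equation}
The constant $C$ depends only on the data.
\end{proposition}

We postpone the proof to Section~\ref{sec:proofblowup} and first draw the consequences.

\subsection{Initial smallness and decay}
Let $B_r(x_0)$ be $\eps$-elementary, with $\eps<1/3$. We introduce the phase function and its superlevel sets
\begin{equation}\label{eq:w}
w:=\Big(0\vee\Big(3\,\frac{(u-c^-)\cdot(c^+-c^-)}{|c^+-c^-|^2}-1\Big)\Big)\wedge1,\qquad E_t:=\{w>t\}.
\end{equation}
Then $w\in SBV$, $J_w\subset J_u$, and $|\nabla w|\le3|\nabla u|/\ell$. By the coarea formula, for every ball $B$,
\begin{equation}\label{eq:coarea}
\int_0^1\bh(E_t,B)\,\mathrm{d}t=\int_B|\nabla w|\dx .
\end{equation}

\begin{lemma}\label{lem:initial}
For every $\eta>0$ there is $\eps>0$ such that the following holds. If $B=B_r(x_0)\subset\Omega'$ is $\eps$-elementary for an almost minimizer and $r\le\eps$, then
\[
|B\cap\{w\ne\chi_H\}|\le\eta r^d,\qquad\int_B|\nabla w|\dx\le\eta r^{d-1}.
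\]
Moreover, $\be(E_t,B_{r/4}(x_0))\le\eta r^{d-1}$ for every $t\in(0,1)$ such that $E_t$ has finite perimeter in $B$ and $\bh(E_t,B)\le16\int_B|\nabla w|\dx$.
\end{lemma}

\begin{proof}
Take a sequence of $1/k$-elementary balls with radii $r_k\le1/k$, and blow up with $\eps_k\equiv1$. Then $\ell_k$ is the number $\ell$ of Definition~\ref{def:elem}. Along a subsequence the rescaled half-spaces converge to a half-space $H$. The rescaled phase functions $w_k$ satisfy $|\nabla w_k|\le3|\nabla u_k|$. Outside a set of vanishing measure they agree with the characteristic functions of these half-spaces, and there $\nabla w_k=0$ a.e. Since $\nabla u_k$ is bounded in $L^{p^-}$ by \eqref{eq:upper}, it follows that $\nabla w_k\to0$ in $L^1$.

For any admissible levels $t_k$, the sets $E_k=\{w_k>t_k\}$ therefore converge to $H$, and the area of their holes tends to zero. Their perimeters are bounded, so that $\be_k(1)$ is bounded. With the rescaled constants $c^\pm$ we have $z_k\to0$ in measure. By \eqref{eq:nodefect} we get $\be_k(1/4)\to0$. The lemma follows by contradiction.
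\end{proof}

\begin{lemma}\label{lem:decay}
There is $C_0>0$ such that for every $\theta\in(0,1/4)$ there is $\delta>0$ with the following property. Let $u$ be an almost minimizer, let $E$ have finite perimeter in $B=B_r(x)\subset\Omega'$, and let $\delta^{-1}r^{d-1+\sigma}\le M\le\delta r^{d-1}$. If
\[
\be(E,B)\le M,\qquad\bh(E,B)\le\delta M,\qquad\bb(E,B)\le\delta,
\]
then $\be(E,B_{\theta r}(x))\le C_0\theta^{d-1+\alpha_*}M$.
\end{lemma}

\begin{proof}
Suppose that the conclusion fails along a sequence with $\delta_k\to0$. Setting $\eps_k:=M_kr_k^{1-d}\to0$ and passing to a subsequence, we obtain a blow-up sequence and sets $E_k$ which converge to a half-space $H$. They satisfy (a) of Proposition~\ref{prop:blowup}, with $\be_k(1)\le2$.

Let $B'\Subset H^+\cap B_1$ be a ball. After a further subsequence and an arbitrarily small enlargement of $B'$, we have $\hd(E_k^-\cap\partial B')\to0$. Lemma~\ref{lem:iso}(i), applied to $A=E_k^-\cap B'$, gives $\hd(\partial^*E_k\cap B')\to0$. Hence $\hd(J_k\cap B')\to0$. The same holds on the other side of $\partial H$. Lemma~\ref{lem:sobolev} now provides constants $c_k^\pm$ for which (b) holds; if one side does not meet $B_1$, the corresponding constant is arbitrary. By Proposition~\ref{prop:blowup} and \ref{f2},
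\[
\limsup_k\be_k(\theta)\le C\int_{B_\theta}|\nabla v|^q\dy\le C'\theta^{d-1+\alpha_*},
\]
with $C'$ depending only on the data. This is a contradiction if $C_0>C'$.
\end{proof}

\subsection{Proof of the $\eps$-regularity theorem}

\begin{proof}[Proof of Theorem~\ref{thm:eps}]
Let $\alpha:=\frac12\min\{\alpha_*,\sigma\}$. Fix $\theta\in(0,1/32)$ such that
\[
C_0\theta^{\alpha_*}\le\theta^\alpha,\qquad C_1\theta^{1/2}\le\tfrac12\theta^{\alpha/2}.
\]
Let $\delta<1$ be given by Lemma~\ref{lem:decay}, and set $\Theta:=4C_1\theta^{-d-1}$. We shall choose $\eta>0$ small in terms of these constants, and then $\eps$ small in terms of $\eta$. Let $w$ and $E_t$ be as in \eqref{eq:w}.

\smallskip
\noindent\emph{Step 1: iteration at a fixed center.} Fix $x\in B_{r/8}(x_0)$, and set
\[
\rho_i:=\theta^ir/8,\qquad B^i:=B_{\rho_i}(x),\qquad M_i:=\eta\,\theta^{i\alpha}\rho_i^{d-1}.
\]
Let $T_x$ be the set of those $t\in(0,1)$ which are admissible in Lemma~\ref{lem:initial} and satisfy
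\[
\bh(E_t,B^i)\le16(i+1)^2\int_{B^i}|\nabla w|\dy\qquad\text{for all }i\ge0 .
\]
By \eqref{eq:coarea} and Chebyshev's inequality, $(0,1)\setminus T_x$ has measure at most $\frac1{16}(1+\frac{\pi^2}6)<\frac14$. We claim that, for $t\in T_x$ and all $i\geq0$,
\begin{equation}\label{eq:claim}
\be(E_t,B^i)\le M_i,\qquad\bh(E_t,B^i)\le\delta M_i,\qquad\bb(E_t,B^i)\le\Theta\eta^{1/2}\theta^{i\alpha/2}.
\end{equation}

We first show that the first inequality implies the second. Let $\Lambda:=(M_i\rho_i^{-d})^{1/p(x)}$. For small $\eps$ we have $1\le\Lambda\le1/\rho_i$, so that $\Lambda^{p(x)-p(y)}\le2$ on $B^i$ by \ref{P2}. From $|\nabla u|\le\Lambda+\Lambda^{1-p(y)}|\nabla u|^{p(y)}$ we get
\[
\int_{B^i}|\nabla u|\dy\le C\Lambda^{1-p(x)}M_i\le C\big(\eta^{-1}r\,\theta^{i(1-\alpha)}\big)^{1-1/p(x)}M_i .
\]
Again by \ref{P2}, $\ell\ge\frac12r^{1-1/p(x)}$. Therefore
\[
\bh(E_t,B^i)\le C\eta^{-1}(i+1)^2\,\theta^{i(1-\alpha)(1-1/p^-)}M_i .
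\]
This is at most $\delta M_i$ for $i\ge i_0$, where $i_0$ does not depend on $\eps$. For $i<i_0$ the bound follows from $\bh(E_t,B^i)\le16\int_{B_r(x_0)}|\nabla w|\dy$ and Lemma~\ref{lem:initial}, if $\eps$ is small.

For $i=0$, the first and the third inequality hold by Lemma~\ref{lem:initial}. Assume \eqref{eq:claim} for some $i$. If $\eta$ is small and $r^\sigma\le\delta\eta$, then Lemma~\ref{lem:decay} applies in $B^i$ with $M=M_i$. It gives $\be(E_t,B^{i+1})\le\theta^{d-1+\alpha}M_i=M_{i+1}$. If also $r\le\eta^{1/2}$, Lemma~\ref{lem:flat} gives
\[
\bb(E_t,B^{i+1})\le\tfrac12\Theta\eta^{1/2}\theta^{(i+1)\alpha/2}+2C_1\theta^{-d}\eta^{1/2}\theta^{i\alpha/2}\le\Theta\eta^{1/2}\theta^{(i+1)\alpha/2}.
\]
This proves \eqref{eq:claim}.

\smallskip
\noindent\emph{Step 2: the level sets coincide.} Let $x\in B_{r/8}(x_0)$ be a Lebesgue point of $w$. Choose $t,t'\in T_x$ with $t<1/4$ and $t'>3/4$. The set $A:=E_t\setminus E_{t'}$ satisfies
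\[
\partial^*A\cap E_t^{(1)}\subset\partial^*E_{t'}\setminus\partial^*E_t\subset(J_u\setminus\partial^*E_t)\cup(\partial^*E_{t'}\setminus J_u).
\]
By \eqref{eq:claim}, the quantity $Q$ of Lemma~\ref{lem:iso}, for $D=E_t$, satisfies $Q(\rho)\le2\theta^{1-d}\eta\rho^{d-1}$ for all $\rho\le\rho_0$. Also $A\subset\{w\ne\chi_H\}$, and this set has small measure. By Lemma~\ref{lem:iso}(iii), $x\notin A^{(1)}$. Hence $w(x)\notin[1/4,3/4]$.

It follows that, in $B_{r/8}(x_0)$, all the sets $E_t$ with $t\in[1/4,3/4]$ agree with $E:=E_{1/2}$ up to Lebesgue null sets. Every $T_x$ meets $[1/4,3/4]$. Thus \eqref{eq:claim} yields, for every ball $B_\rho(x)\subset B_{r/8}(x_0)$,
\begin{equation}\label{eq:morrey}
\begin{gathered}
\be(E,B_\rho(x))+\bh(E,B_\rho(x))\le C_\theta\,\eta\,(\rho/r)^\alpha\rho^{d-1},\\
\bb(E,B_\rho(x))\le C_\theta\,\eta^{1/2}(\rho/r)^{\alpha/2}.
\end{gathered}
\end{equation}

\smallskip
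\noindent\emph{Step 3: conclusion.} By \eqref{eq:morrey}, the rectifiable set $J_u\triangle\partial^*E$ has $(d-1)$-dimensional density zero at every point of $B_{r/8}(x_0)$. So it is $\hd$-null there. In this ball, $K_u$ is then the set of points all of whose neighborhoods meet both $E^+$ and $E^-$ in positive measure.

We apply Lemma~\ref{lem:iso}(iii), with $A=D=E^\pm$, at all points of $B_{\rho/2}(x)$. For $B_\rho(x)\subset B_{r/8}(x_0)$ we find
\begin{equation}\label{eq:clear}
|E^\pm\cap B_\rho(x)|\le c_0(\rho/2)^d\quad\Longrightarrow\quad|E^\pm\cap B_{\rho/2}(x)|=0 .
\end{equation}
In the case of one phase this gives $K_u\cap B_{r/16}(x_0)=\emptyset$.

In the case of two phases, let $x\in K_u$ with $B_\rho(x)\subset B_{r/8}(x_0)$. Let $H'$ be an optimal half-space for $\beta:=\bb(E,B_\rho(x))$. By \eqref{eq:clear}, every point of $K_u\cap B_{\rho/2}(x)$ lies within $C\beta^{1/d}\rho$ of $\partial H'$. Conversely, a ball of radius $C\beta^{1/d}\rho$ centered on $\partial H'\cap B_{\rho/2}(x)$ meets both phases, and hence meets $K_u$. So $K_u$ is Reifenberg flat, with flatness at most $C(\rho/r)^\gamma$ at scale $\rho$, where $\gamma:=\alpha/(2d)$. Such a set is a $C^{1,\gamma}$ hypersurface \cite[Proposition~9.1]{DKT}. Near each of its points the two sides are occupied by different phases, so that it coincides with $\partial^*E$. The lower bound on the area follows from the relative isoperimetric inequality, since $E$ is close to $H$.
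\end{proof}

\subsection{Proof of the blow-up result}\label{sec:proofblowup}

\begin{proof}[Proof of Proposition~\ref{prop:blowup}]
Every subsequence satisfies the hypotheses with the same $v$, so we may pass to subsequences freely. We have $\nabla z_k=\nabla u_k$ and $J_{z_k}\subset J_k\cup\partial^*E_k$, and the last set has bounded measure. Hence $\nabla u_k\rightharpoonup\nabla v$ in $L^{p^-}(B_1)$, and \eqref{eq:lsc} gives the bound on $\int_{B_1}|\nabla v|^q\dy$. In particular $v$ is of class $W^{1,q}$ on each side of $\partial H$. We denote by $C$ also constants depending on $\sup_k\be_k(1)$, except in \eqref{eq:Y} and in Step 4.

\smallskip
\noindent\emph{Step 1: an exceptional set.} We find levels $t_k\le r_k^{-\sigma}$ such that $A_k:=\{|z_k|>t_k\}$ has finite perimeter and, for some $\bar q>q$,
\begin{gather}
|A_k\cap B_{1/2}|+\hd\big(B_{1/2}\cap\partial^*A_k\setminus(J_k\cup\partial^*E_k)\big)=o(\eps_k),\label{eq:A}\\
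\bar z_k:=z_k\chi_{B_1\setminus A_k}\to v\quad\text{in }L^{\bar q}(B_{1/2}).\label{eq:zbar}
\end{gather}
For any $\tau_k>0$, the coarea formula gives $t_k\in(\tau_k/2,\tau_k)$ for which the second term in \eqref{eq:A} is at most
\begin{equation}\label{eq:level}
\frac2{\tau_k}\int_{B_{1/2}\cap\{|z_k|>\tau_k/2\}}|\nabla u_k|\dy .
\end{equation}

Suppose first that $\eps_k\equiv1$. By the Sobolev embedding, $v\in L^{\bar q}$ for some $\bar q>q$. Choose $\tau_k\to+\infty$ so slowly that $\tau_k\le r_k^{-\sigma}$ and $\tau_k^{\bar q}\,|\{|z_k-v|>1\}|\to0$. Then $|\bar z_k|^{\bar q}$ is equiintegrable, and \eqref{eq:A}--\eqref{eq:zbar} follow.

Suppose now that $\eps_k\to0$. Fix $q_1\in(1,q)$ with $q_2:=q_1d/(d-1)>q$. Then $\nabla u_k$ is bounded in $L^{q_1}$ for large $k$. Let
\[
\tau_k:=\eps_k^{-1/q_1}\le r_k^{-\sigma},\qquad\phi_k:=|z_k|\wedge\tau_k .
\]
We claim that $\phi_k$ is bounded in $L^{q_2}(B_{1/2})$. Let $D$ be one of the sets $E_k^\pm$. On $D$ the function $\phi_k$ agrees with $|u_k-c_k^\pm|\wedge\tau_k$, which jumps only on $J_k$. By (a),
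\begin{equation}\label{eq:junk}
\hd(J_k\cap D^{(1)})+\Dev_k(E_k,B_1)\le C\eps_k .
\end{equation}
By (b) there is $T$ such that $|\{|z_k|>T\}|\le c_0$ for large $k$. We apply Lemma~\ref{lem:iso}(ii) to $D\cap\{\phi_k>t\}$ and integrate over $t\in(T,\tau_k)$. The coarea formula and \eqref{eq:junk} give
\[
\int_{D\cap B_{3/4}}\phi_k\dy\le CT+C\int_{B_1}|\nabla u_k|\dy+C\tau_k\eps_k\le C .
\]
Next, let $1\le a\le q_1$, and let $\chi\in C_c^\infty(B_\rho;[0,1])$. We apply Lemma~\ref{lem:iso}(i) and the isoperimetric inequality to the sets $D\cap\{\chi\phi_k^a>t\}$, and integrate over $t\in(0,\tau_k^a)$. With Minkowski's and Young's inequalities we obtain
\begin{align*}
\|\chi\phi_k^a\|_{L^{d/(d-1)}(D)}&\le C\int_D|\nabla(\chi\phi_k^a)|\dy+C\tau_k^a\eps_k\\
&\le C_\chi\int_{B_\rho}\big(\phi_k^a+|\nabla u_k|^a\big)\dy+C .
\end{align*}
Thus a bound in $L^a$ improves to a bound in $L^{ad/(d-1)}$ on any smaller ball. The claim follows in finitely many steps.

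The claim implies \eqref{eq:zbar} for every $\bar q\in(q,q_2)$, and also
\[
|B_{1/2}\cap\{|z_k|>\tau_k/2\}|\le C\tau_k^{-q_2}=C\eps_k^{d/(d-1)}=o(\eps_k).
\]
By H\"older's inequality, \eqref{eq:level} is at most $C\tau_k^{-1-q_2(1-1/q_1)}$. Since $q_2>q_1$, this is $o(\tau_k^{-q_1})=o(\eps_k)$. So \eqref{eq:A} holds.

\smallskip
We collect the irregular part of the interface in the sets
\[
Z_k:=\partial^*E_k\setminus A_k^{(0)},\qquad\Gamma_k:=(J_k\setminus\partial^*E_k)\cup Z_k .
\]
Along a subsequence, a.e.\ $s\in(0,1/2)$ satisfies
\begin{equation}\label{eq:good}
\hd(\partial B_s\cap A_k)=o(\eps_k),\qquad\hd\big(\partial B_s\cap(E_k\triangle H)\big)\to0 .
\end{equation}
Note that $Z_k\subset\partial^*(A_k\cap E_k^+)\cup\partial^*(A_k\cap E_k^-)$. Lemma~\ref{lem:iso}(i) for the sets $A_k\cap E_k^\pm\cap B_s$, together with (a), \eqref{eq:A} and \eqref{eq:good}, shows that $\hd(Z_k\cap B_s)\le C\eps_k$. Hence we may assume that the measures
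\[
\mu_k(U):=\int_U|\nabla u_k|^{p_k}\dy+\frac1{\eps_k}\hd(\Gamma_k\cap U)
\]
converge locally weakly$^*$ in $B_{1/2}$ to a Radon measure $\mu$. We call $s$ \emph{good} if \eqref{eq:good} holds, $\mu(\partial B_s)=0$, and, for every $k$, the sphere $\partial B_s$ meets $J_k\cup\partial^*E_k\cup\partial^*A_k$ in a null set and the traces of $u_k$, $\chi_{E_k}$, $\chi_{A_k}$ on it agree with their restrictions. Almost every $s\in(0,1/2)$ is good.

\smallskip
\noindent\emph{Step 2: a lower bound for the surface energy.} Let
\[
\psi_k:=\psi\big(\ell_k(c_k^+-c_k^-)\big),\qquad\vartheta_k:=1+\psi_k ,
\]
and, for a good radius $s$, let
\[
Y_k:=S_k(u_k,B_s)-\vartheta_k\bm_k(E_k,B_s).
\]
We show that
\begin{equation}\label{eq:Y}
\hd(\Gamma_k\cap B_s)+\Dev_k(E_k,B_s)\le CY_k+o(\eps_k),
\end{equation}
where $C$ depends only on $L$.

Define $\Psi_k\in SBV(B_1;[0,\vartheta_k])$ by
\[
\Psi_k:=\begin{cases}\vartheta_k&\text{on }E_k^+\setminus A_k,\\
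0&\text{on }E_k^-\setminus A_k,\\
\frac12+\psi\big(\ell_k(u_k-c_k^-)\big)\wedge\psi_k&\text{on }A_k .\end{cases}
\]
At $\hd$-a.e.\ point of $J_k$, each of the two sides is occupied by one of these three sets. On a side occupied by $E_k^\pm\setminus A_k$, the trace of $u_k$ is within $r_k^{-\sigma}$ of $c_k^\pm$. By \eqref{eq:ell}, replacing this trace by $c_k^\pm$ changes $\psi(\ell_k[u_k])$ by $o(\eps_k)$, uniformly. On $J_k\setminus\Gamma_k$ the two sides are $E_k^+\setminus A_k$ and $E_k^-\setminus A_k$, so that
\begin{equation}\label{eq:regular}
1+\psi(\ell_k[u_k])=\vartheta_k+o(\eps_k)\qquad\text{on }J_k\setminus\Gamma_k .
\end{equation}
In all other cases, the subadditivity and evenness of $\psi$ give $|[\Psi_k]|\le\frac12+\psi(\ell_k[u_k])+o(\eps_k)$. For instance, if one side is $E_k^+\setminus A_k$ and the other is $A_k$, with trace $b$, then
\[
|[\Psi_k]|=\tfrac12+\big(\psi_k-\psi(\ell_k(b-c_k^-))\big)^+\le\tfrac12+\psi\big(\ell_k(c_k^+-b)\big).
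\]
Therefore
\[
|[\Psi_k]|+\tfrac12\chi_{\Gamma_k}\le1+\psi(\ell_k[u_k])+o(\eps_k)\qquad\text{on }J_k .
\]
By (a) and \eqref{eq:A}, the set $(J_{\Psi_k}\cup\Gamma_k)\setminus J_k$ has measure $o(\eps_k)$ in $B_s$. Moreover, $\int_{B_1}|\nabla\Psi_k|\dy\le C\ell_k=o(\eps_k)$. The coarea formula then yields
\[
S_k(u_k,B_s)\ge\int_0^{\vartheta_k}P_k(\{\Psi_k>t\},B_s)\,\mathrm{d}t+\tfrac12G_k(\Gamma_k\cap B_s)-o(\eps_k).
\]
Each set $\{\Psi_k>t\}$ agrees with $E_k$ outside $A_k$. By \eqref{eq:trace} and \eqref{eq:good}, its perimeter in $B_s$ is at least $\bm_k(E_k,B_s)-o(\eps_k)$, uniformly in $t$. Thus $G_k(\Gamma_k\cap B_s)\le2Y_k+o(\eps_k)$.

On the other hand, \eqref{eq:regular} and (a) give
\[
S_k(u_k,B_s)\ge\vartheta_k\big(P_k(E_k,B_s)-G_k(Z_k\cap B_s)\big)-o(\eps_k).
\]
Hence $\Dev_k(E_k,B_s)\le Y_k/\vartheta_k+G_k(Z_k\cap B_s)+o(\eps_k)$, and \eqref{eq:Y} follows.

\smallskip
\noindent\emph{Step 3: the competitor.} Let $s<s'$ be good radii. Choose $F_k$ with $F_k\triangle E_k\Subset B_s$ and $P_k(F_k,B_s)\le\bm_k(E_k,B_s)+\eps_k/k$.

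We claim that $F_k\to H$ in measure. By \eqref{eq:trace} and \eqref{eq:good}, the sets $F_k':=(F_k\cap B_s)\cup(H\setminus B_s)$ satisfy $P_k(F_k',B_1)\le P_k(H,B_1)+o(1)$. So any limit point $F$ agrees with $H$ outside $B_s$, and its perimeter for the norm $g_0:=g(x_0,\cdot)$ is not larger than that of $H$. Now $g_0(\nu)\ge\nabla g_0(\nu_H)\cdot\nu$ for unit vectors $\nu$, with equality only at $\nu=\nu_H$. Since $D\chi_F(B_1)=D\chi_H(B_1)$, we get $\nu_F=\nu_H$ on $\partial^*F\cap B_1$. Hence $F=H$ in $B_1$.

Let $\varphi^\pm\colon\R^d\to\R^m$ be Lipschitz. Let $\chi\in C_c^\infty(B_{s'};[0,1])$, with $\chi=1$ on $B_s$ and $|\nabla\chi|\le2/(s'-s)$. Define
\[
\hat u_k:=\begin{cases}c_k^\pm+\chi\varphi^\pm+(1-\chi)\bar z_k&\text{on }F_k^\pm\cap B_{s'},\\ u_k&\text{on }B_1\setminus B_{s'}.\end{cases}
\]
We estimate its surface energy, writing $R:=B_{s'}\setminus B_s$.
\begin{itemize}
\item In $B_s$, the function $\hat u_k$ jumps only on $\partial^*F_k$. By \eqref{eq:ell}, $S_k(\hat u_k,B_s)\le\vartheta_k\bm_k(E_k,B_s)+o(\eps_k)$.
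\item In $R$, we have $J_{\hat u_k}\subset J_k$ up to a set of measure $o(\eps_k)$, by (a) and \eqref{eq:A}. On $J_k\setminus\Gamma_k$, the function $\hat u_k$ satisfies \eqref{eq:regular} as well. Hence
\[
S_k(\hat u_k,R)\le S_k(u_k,R)+C\hd(\Gamma_k\cap R)+o(\eps_k).
\]
\item On $\partial B_{s'}$, the function $\hat u_k$ jumps only on $A_k$. By \eqref{eq:good} this costs $o(\eps_k)$.
\end{itemize}
Inserting $\hat u_k$ in \eqref{eq:mink}, we obtain
\begin{multline*}
\int_{B_s}f_k(y,\nabla u_k)\dy+\frac{Y_k}{\eps_k}\le\sum_\pm\int_{F_k^\pm\cap B_s}f_k(y,\nabla\varphi^\pm)\dy+C\mu_k(R)\\
+C\sum_\pm\int_{E_k^\pm\cap R}\Big(|\nabla\varphi^\pm|^{p_k}+\Big|\frac{\bar z_k-\varphi^\pm}{s'-s}\Big|^{p_k}\Big)\dy+o(1).
\end{multline*}
Set $\varphi:=\varphi^\pm$ on $H^\pm$, and
\[
I(s):=\limsup_k\Big(\int_{B_s}f_k(y,\nabla u_k)\dy+\frac{Y_k}{\eps_k}\Big).
\]
By \eqref{eq:zbar} and the convergence of $F_k$, we conclude that
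\begin{equation}\label{eq:limit}
I(s)\le\int_{B_s}f_0(\nabla\varphi)\dy+C\mu(R)+C\int_R\Big(|\nabla\varphi|^q+\Big|\frac{v-\varphi}{s'-s}\Big|^q\Big)\dy .
\end{equation}

\smallskip
\noindent\emph{Step 4: conclusion.} By density, \eqref{eq:limit} holds for every $\varphi$ which is of class $W^{1,q}$ on each of the two sets $H^\pm\cap B_1$. Take such a $\varphi$ with $\varphi=v$ outside $B_s$, and let $s'\downarrow s$. We get
\[
I(s)\le\int_{B_s}f_0(\nabla\varphi)\dy .
\]
By \eqref{eq:Y} we have $Y_k\ge-o(\eps_k)$, so \eqref{eq:lsc} gives $\int_{B_s}f_0(\nabla v)\dy\le I(s)$. As the two sides can be varied independently, $v$ is a free minimizer on each of them in $B_{1/2}$. The choice $\varphi=v$, together with \eqref{eq:Y}, gives \eqref{eq:nodefect} for good radii. By monotonicity it holds for all $s<1/2$.
\end{proof}

\section{The size of the singular set}\label{sec:size}

From now on $\eps$ is the constant of Theorem~\ref{thm:eps}.

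\begin{lemma}\label{lem:porous}
There is $\kappa_0>0$ with the following property. Let $u$ be an almost minimizer, let $x\in K_u$ and $r\le\kappa_0$, and assume that $B_r(x)\subset\Omega'$. Then $B_r(x)$ contains an $\eps$-elementary ball with two phases and radius at least $\kappa_0r$.
\end{lemma}

\begin{proof}
Suppose that the statement fails for $\kappa_0=1/k$ in the balls $B_{r_k}(x_k)$, and blow up with $\eps_k\equiv1$. By \eqref{eq:upper} and Theorem~\ref{thm:pp},
\[
u_k=v_k+\sum_lb_k^l\chi_{P_k^l},
\]
where $\|v_k\|_{L^\infty}$, $\hd(J_{v_k})$ and $\sum_l\hd(\partial^*P_k^l\cap B_1)$ are bounded, and $\nabla v_k=\nabla u_k$. We order the pieces by volume and pass to a subsequence. By \cite[Theorems~4.8 and~4.19]{AFP}, $v_k\to v$ in $L^1$ and $P_k^l\to P^l$ in measure, where $(P^l)$ is a Caccioppoli partition, $v\in SBV(B_1;\R^m)$, and $\hd(J_v)<+\infty$. By \eqref{eq:lsc}, $\nabla v\in L^q$. We may also assume that each sequence $b_k^l-b_k^{l'}$ either converges or tends to infinity in norm.

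Let $\Gamma:=J_v\cup\bigcup_l(\partial^*P^l\cap B_1)$. At $\hd$-a.e.\ $y\in\Gamma$ the following facts hold. The set $\Gamma$ has an approximate tangent plane. Its two sides are occupied by two pieces $P^{l^+}$ and $P^{l^-}$, possibly equal. The function $v$ has one-sided limits $v^\pm(y)$. Finally, $\int_{B_\rho(y)}|\nabla v|^q=o(\rho^{d-1})$. We call such a point \emph{active} if
\[
\lim_k\big|v^+(y)+b_k^{l^+}-v^-(y)-b_k^{l^-}\big|\in(0,+\infty].
\]

\smallskip
\noindent\emph{Case 1: there is an active point $y$.} As $\rho\to0$, the gradients of the functions $\rho^{1/q-1}v(y+\rho\,\cdot)$ tend to zero in $L^q(B_1)$, and their jump sets concentrate on the tangent plane. We apply Lemma~\ref{lem:sobolev} on the two half-balls. Along a sequence $\rho\to0$ there are constants $a_\rho^\pm$ such that
\[
\rho^{1/q-1}\big(v(y+\rho\,\cdot)-a_\rho^\pm\big)\to0
\]
in measure on the corresponding half-ball. In particular $a_\rho^\pm\to v^\pm(y)$. For fixed $\rho$, condition \ref{P2} gives
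\begin{equation}\label{eq:scale}
(\rho r_k)^{1-1/p(x_k+r_ky)}=(1+o(1))\,\rho^{1-1/q}\,\ell_k .
\end{equation}
Hence, for a small fixed $\rho$ and all large $k$, the ball $B_{\rho r_k}(x_k+r_ky)$ is $\eps$-elementary with two phases, with $c^\pm=\ell_k(a_\rho^\pm+b_k^{l^\pm})$. This is a contradiction.

\smallskip
\noindent\emph{Case 2: there is no active point.} Fix $l_0$ with $|P^{l_0}|>0$. The union of the pieces $P^l$ for which $b_k^l-b_k^{l_0}$ converges has zero perimeter in $B_1$, so it is all of $B_1$. Thus $u_k-b_k^{l_0}$ converges in measure to a function $\tilde v\in GSBV^{p^-}(B_1;\R^m)$. Since no point is active, $\hd(J_{\tilde v})=0$, and so $\tilde v\in W^{1,p^-}(B_1;\R^m)$.

Proposition~\ref{prop:blowup}, with $E_k=B_1$ and $H\supset B_1$, shows that $\tilde v$ is a free minimizer in $B_{1/2}$. Let $a_\rho$ be the mean value of $\tilde v$ on $B_\rho$. By \ref{f2} and the Poincar\'e inequality,
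\[
\rho^{-d}\int_{B_\rho}|\tilde v-a_\rho|\dy\le C\rho^{1-1/q+\alpha_*/q}.
\]
By \eqref{eq:scale} with $y=0$, for a small fixed $\rho$ and all large $k$ the ball $B_{\rho r_k}(x_k)$ is $\eps$-elementary with one phase. Theorem~\ref{thm:eps} gives $x_k\notin K_{u^{(k)}}$, which is again a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Call a point of $K_u$ regular if it has a neighborhood in which $K_u$ is a $C^{1,\gamma}$ hypersurface that agrees with $J_u$ up to a null set. Let $\Sigma$ be the set of the remaining points of $K_u$. Then $\Sigma$ is relatively closed, and (ii) holds.

Let $S\subset\Sigma\cap\Omega'$ be compact. Let $S_r$ be its open $r$-neighborhood, and set $\mathcal M(r):=\hd(J_u\cap S_r)$. For small $r$, choose a maximal $r$-separated set $\{x_i\}\subset S$, with $n(r)$ elements. The balls $B_{2r}(x_i)$ cover $S_r$, so that $\mathcal M(r)\le Cn(r)r^{d-1}$ by \eqref{eq:upper}.

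By Lemma~\ref{lem:porous}, each of the disjoint balls $B_{r/2}(x_i)$ contains an $\eps$-elementary ball $B_{\rho_i}(y_i)$ with two phases and $\rho_i\ge\kappa_0r/2$. By Theorem~\ref{thm:eps}, $B_{\rho_i/16}(y_i)$ does not meet $\Sigma$. Hence $B_{\rho_i/32}(y_i)\subset S_r\setminus S_{\kappa_1r}$, where $\kappa_1:=\kappa_0/64$. This ball contains a portion of $J_u$ of area at least $c\rho_i^{d-1}$. Therefore
\[
\mathcal M(r)-\mathcal M(\kappa_1r)\ge c'n(r)r^{d-1}\ge c''\mathcal M(r).
\]
Iterating, we get $\mathcal M(r)\le C_Sr^{\delta'}$, where $\delta'>0$ depends only on $\kappa_1$ and $c''$. Then $n(r)\le C_Sr^{1-d+\delta'}$, which proves (iii).

As $\Omega'$ is arbitrary, $\hd(\Sigma)=0$. Together with the definition of regular points and with $\hd(J_u\setminus K_u)=0$, this gives (i).
\end{proof}

\appendix
\section{The decay condition for the frozen integrands}\label{sec:app}

\begin{proof}[Proof of Proposition~\ref{prop:cases}]
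By H\"older's inequality it is enough to prove that free minimizers satisfy
\begin{equation}\label{eq:Ls}
\|\nabla v\|_{L^s(H\cap B_{1/4})}\le C\|\nabla v\|_{L^q(H\cap B_1)}\qquad\text{for some }s>dq,
\end{equation}
with $C$ and $s/q$ independent of $x_0$ and $H$.

In case (i), the even reflection of $v$ across $\partial H$ is a $q$-harmonic map near each point of $\partial H\cap B_1$. So \eqref{eq:Ls} holds with $s=\infty$ by \cite{Uhl,Tol,AcF}. If $N$ is uniformly convex, then $D^2f_0(\xi)$ is comparable to $|\xi|^{q-2}$ times the identity. In case (ii), the estimate with $s=\infty$ is then the gradient bound for the conormal problem \cite{Lie}.

For case (iii) we follow the classical difference quotient method; see \cite{CFI} for a related use of low dimension. Let $V(\xi):=|\xi|^{(q-2)/2}\xi$ and $W:=V(\nabla v)$. Choose coordinates in which $e_d$ is normal to $\partial H$. Let $B_{2\rho}(y)\subset B_1$, and let $\chi$ be a cut-off function between $B_{3\rho/2}(y)$ and $B_{2\rho}(y)$. For $i<d$ and small $h$ set
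\[
\Phi_h(x):=x+h\chi(x)e_i,\qquad v_h:=v\circ\Phi_h^{-1}.
\]
The energy of $v_h$ equals $\int f_0(\nabla v\,(D\Phi_h)^{-1})\det D\Phi_h\dx$. This is a $C^2$ function of $h$ with a minimum at $h=0$, and its second derivative is bounded by $C\rho^{-2}\int_{H\cap B_{2\rho}(y)}|W|^2\dx$. By the Euler--Lagrange equation and uniform convexity, the difference of the energies of $v_h$ and $v$ is at least $c\int|V(\nabla v_h)-W|^2\dx$. Hence
\begin{equation}\label{eq:tang}
\int_{H\cap B_\rho(y)}|\partial_iW|^2\dx\le\frac C{\rho^2}\int_{H\cap B_{2\rho}(y)}|W|^2\dx\qquad\text{for }i<d .
\end{equation}
On balls contained in $H$ the argument applies also to $i=d$, so that $W\in W^{1,2}_{\rm loc}(H\cap B_1)$.

Both $\nabla v$ and the stress $T:=Df_0(\nabla v)$ are functions of $W$. These functions are $C^1$ away from the origin, and homogeneous of degrees $2/q$ and $2-2/q$, both less than $2$. At a.e.\ point, $W$ is differentiable in the $L^2$ sense. Hence, at a.e.\ point where $W\ne0$, both $\nabla v$ and $T$ are differentiable in the $L^1$ sense, and their derivatives satisfy $\operatorname{curl}\nabla v=0$ and $\operatorname{div}T=0$. Denoting by $T_i$ the columns of $T$, we get at such points
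\begin{align*}
c|\partial_dW|^2\le\partial_dT:\partial_d\nabla v&=\sum_{i<d}\big(\partial_dT_i\cdot\partial_i\partial_dv-\partial_iT_i\cdot\partial_d\partial_dv\big)\\
&\le C|\partial_dW|\sum_{i<d}|\partial_iW| .
\end{align*}
Since $\nabla W=0$ a.e.\ on $\{W=0\}$, the estimate \eqref{eq:tang} holds for $i=d$ too.

As $d\le3$, the Sobolev inequality on $H\cap B_\rho(y)$, for $y\in\overline H$, gives
\[
\Big(\rho^{-d}\int_{H\cap B_\rho(y)}|W|^6\dx\Big)^{1/6}\le C\Big(\rho^{-d}\int_{H\cap B_{2\rho}(y)}|W|^2\dx\Big)^{1/2}.
\]
Gehring's lemma \cite[Chapter~6]{Giu}, applied to $|W|\chi_H$, improves the exponent $6$ to some $6+\delta$, with $\delta>0$ depending only on the constants. This is \eqref{eq:Ls} with $s=q(6+\delta)/2>3q$.
\end{proof}

\end{document}
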